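# Ground states and vortices of the planar XY and screw dislocation models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the ground states of the classical XY model and of the screw dislocation model on $\mathbb Z^2$, with no hypothesis at infinity. Up to symmetry there are exactly two: the constant and a single vortex. For arbitrary boundary data, two vortices of a minimizer are separated by a fixed fraction of their distance to the boundary. Data of degree $d$ produce exactly $|d|$ vortices on fine lattices. In a square, the boundary energy bounds the number of vortices at the optimal rate.

## 1. Introduction

Fix an even, $2\pi$-periodic function $f$ that is $C^3$ on $[0,\pi]$ and satisfies
$$f(0)=f'(0)=0,\qquad f''(0)=1,\qquad f'>0\text{ on }(0,\pi).$$
The **XY model** is $f(t)=1-\cos t$. The **screw dislocation model** is $f(t)=\frac12\operatorname{dist}(t,2\pi\mathbb Z)^2$.

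A configuration assigns spins $u_x\in\mathbb S^1$ to sites of $\mathbb Z^2$. For each oriented edge choose $m_{xy}=-m_{yx}\in[-\pi,\pi]$ with $u_y=e^{im_{xy}}u_x$. All results hold for every choice of signs on *antipodal* edges, those with $u_y=-u_x$. Summing over the unoriented edges in $A$, put
$$E(A)=\sum f(m_e),\qquad V(A)=\sum|m_e|.$$

The *charge* of a plaquette $p$ is $q(p)=\frac1{2\pi}\operatorname{curl}m(p)\in\mathbb Z$, where the curl is the counterclockwise sum around $p$. A *vortex* is a plaquette with nonzero charge. Plaquettes are identified with their centres. The lattice square $Q_r(a)$ consists of the sites within sup-distance $r$ of $a$.

A *minimizer* is a configuration whose energy cannot be lowered by changing the spins at a given finite set of *free* sites. In a lattice polygon the free sites are the interior ones. A *ground state* is a configuration on $\mathbb Z^2$ that minimizes in every square.

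### Previous results

Alicandro, De Luca, Garroni and Ponsiglione [ADGP], following [AC], proved that for boundary data of degree $d$ the vorticity of minimizers converges to $|d|$ unit charges as the lattice spacing vanishes. The convergence is in the flat norm, which does not detect short dipoles.

Garroni, Petrache and Spadaro [GPS] asked whether boundary energy controls the number of interior defects. For data of total variation at most $2\pi$, they showed that *some* minimizer has at most one vortex. They expected the same of *all* minimizers in the disc with datum $x/|x|$ [GPS, §2.3.1].

Hudson and Ortner [HO] constructed a ground state of net charge one on the triangular lattice. They assume $f(t)\ge t^2/2$ on $[-\pi,\pi]$, which excludes the XY model, and prescribe only the net charge.

Garban and de Montgolfier [GM] bound the bulk energy of circle-valued lattice harmonic maps in a cube of side $n$ in $\mathbb Z^k$ by $Cn^{k-2}\log^2n$. Their lower bound is of order $n^{k-2}\log n$, and their Open Problem 1 asks for the optimal order.

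For the continuum Ginzburg–Landau energy, the vortices of minimizers were counted in [BBH], and entire minimizers were classified in [Sh, M, S1]. Minimality of the radial vortex in the disc was proved recently in [CLWY, IN]. These arguments use rotational symmetry or Pohozaev identities, which the lattice lacks.

### New results

Constants $c,C>0$ depend only on $f$, unless other data have been fixed.

**Theorem 1 (ground states).**

(a) Every nonconstant ground state has exactly one vortex $a$. Its charge is $\pm1$, and $m\mp\nabla\arg(x-a)\in\ell^2$.

(b) Nonconstant ground states exist.

(c) For the XY model, and for every $f$ strictly convex on $[-\pi,\pi]$, the position and sign of the vortex determine the ground state up to a global rotation of the spins.

**Theorem 2 (no dipoles, for arbitrary boundary data).** If $a$ is a vortex of a minimizer in $Q_R(a)$, there is no other vortex within distance $cR$ of $a$.

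In particular, the number of vortices in a compact subset of a domain is bounded independently of both the lattice spacing and the boundary data.

**Theorem 3 (all degrees).** Let $\Omega$ be a bounded, simply connected Lipschitz domain. Let $g$ be a Lipschitz map of degree $d$ from a neighbourhood of $\partial\Omega$ to $\mathbb S^1$. On $\varepsilon\mathbb Z^2$, let the free sites lie in $\Omega$ and include all sites of $\Omega$ farther than $3\varepsilon$ from $\partial\Omega$. Put $u=g$ at the other sites near $\overline\Omega$.

For small $\varepsilon$, every minimizer has exactly $|d|$ vortices, all of charge $\operatorname{sgn}d$. Their distances from each other and from $\partial\Omega$ are bounded below independently of $\varepsilon$.

**Theorem 4 (boundary energy controls the defects).** Every minimizer in a square $Q$ of side $n$ has at most $C\sqrt{nE(\partial Q)}$ vortices.

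Data that wind uniformly $d\le n$ times show that this order is optimal.

**Theorem 5 (degree one, at every lattice spacing).** Let $\Gamma$ be a simple counterclockwise lattice circuit. Suppose that $m_e\in(0,\pi)$ along $\Gamma$ and $\sum_\Gamma m_e=2\pi$. Then every minimizer inside $\Gamma$ has exactly one vortex.

This covers the datum $x/|x|$ on discs and squares, and so confirms the expectation of [GPS]. The last result answers the question of [GM].

**Proposition 6.** There is $c_1>0$ such that, for $k\ge2$ and large $n$, the map $u_x=\exp(ic_1x_1\log n/n)$ minimizes in $\{0,\dots,n\}^k$. Hence the order $n^{k-2}\log^2n$ is optimal.

We prove Theorem 5 first, by planar topology. A blow-down argument then reduces Theorem 1(a) to it. Theorem 2 follows because the cost of moving an isolated vortex is nearly harmonic in its new position, and nonnegative. Theorems 3 and 4 build on Theorem 2.

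## 2. Preliminaries

A *form* is an antisymmetric function on oriented edges. Inner products and norms are those of $\ell^2$ over unoriented edges. A form with curl in $2\pi\mathbb Z$ agrees modulo $2\pi$ with the increments of a configuration. It is therefore a competitor for $m$ in a rectangle if it equals $m$ on the boundary.

Minimizers in squares exhausting $\mathbb Z^2$ have a subsequence along which $u$, $m$ and $q$ converge pointwise. The limit is a ground state.

Put $W(t)=f(t)-t^2/2$. Since $|W'(t)|\le Ct^2$ almost everywhere,
$$|W(t)|\le C|t|^3,\qquad |W(t+s)-W(t)|\le C|s|(t^2+s^2).\tag{2.1}$$
Moreover, for all real $s$,
$$c(t-s)^2-C|s|^3\le f(t)-st+\tfrac12s^2\le C(t-s)^2+C|s|^3,\tag{2.2}$$
where the lower bound holds for $|t|\le\pi$ and the upper bound for all $t$. To see this, fix a large $K$. If $|t|\le K|s|$, write the middle term as $\frac12(t-s)^2+W(t)$. Otherwise use $f(t)\le Ct^2$, and $f(t)\ge ct^2$ on $[-\pi,\pi]$.

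At a free site $x$ of a minimizer,
$$\sum_{y\sim x}f'(m_{xy})=0,\tag{2.3}$$
and antipodal edges contribute zero. Indeed, if $f'(\pi^-)>0$, an antipodal edge at $x$ would give the energy a concave corner as a function of $u_x$, which is impossible at a minimum.

Let $\Delta$ be the graph Laplacian. The potential kernel $G$ satisfies [LL, §4.4]
$$\Delta G=2\pi\delta_0,\quad G(0)=0,\quad G(1,0)=\tfrac\pi2,\quad G(1,1)=2,\quad G(x)=\log|x|+\text{const}+O(|x|^{-2}).$$
For a plaquette $a$, put $\sigma_a(e)=G(e_R-a)-G(e_L-a)$, where $e_R$ and $e_L$ are the plaquettes to the right and left of $e$. Then
$$\begin{gathered}\operatorname{curl}\sigma_a=2\pi\delta_a,\qquad \operatorname{div}\sigma_a=0,\qquad \|\sigma_a-\sigma_b\|^2=4\pi G(a-b),\\ \sigma_a=\nabla\arg(x-a)+O(|x-a|^{-2}).\end{gathered}\tag{2.4}$$
In particular, $\sum|\sigma_a|^3<\infty$.

**Lemma 2.1.** Let $A$ be a set of free sites of a minimizer. If the spins at the outer neighbours of $A$ lie in a closed arc $I$ of length less than $\pi$, so do the spins in $A$.

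*Proof.* Retract the circle onto $I$ by mapping the complementary arc linearly onto $I$, and apply this map to the spins in $A$. No distance increases. If some spin in $A$ was outside $I$, some edge joined such a spin to one in $I$, and that distance strictly decreases. ∎

So a minimizer in a rectangle $P$ with $V(\partial P)<\pi$ takes values in an arc of length at most $V(\partial P)$, and has no vortex.

## 3. Proof of Theorem 5

Work in the graph of sites and edges on or inside $\Gamma$. For an angle $\alpha$, let $S^+_\alpha$, $S^-_\alpha$ and $Z_\alpha$ be the sets where $\operatorname{Im}(e^{-i\alpha}u)$ is positive, negative and zero. Each of $S^\pm_\alpha$ meets $\Gamma$ in a nonempty arc, and $Z_\alpha$ contains at most two sites of $\Gamma$. We will use that every nonempty finite subset of $\mathbb Z^2$ has at least three outer neighbours.

Step 1 adapts the reflection argument of [BCP]. Step 2 follows the standard proof of Tutte's embedding theorem [T].

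**Step 1: the sets $S^\pm_\alpha$ are connected.** Otherwise some component $A$, say of $S^+_\alpha$, misses $\Gamma$. Reflect its spins in the line $\mathbb Re^{i\alpha}$. This strictly lowers the energy of edges from $A$ to $S^-_\alpha$ and preserves that of all others. So all outer neighbours of $A$ lie in $Z_\alpha$, and the reflected configuration is also a minimizer.

One of these neighbours is free. In (2.3) at that site, the terms coming from $A$ are nonzero and have a common sign. The reflection reverses them and leaves the other terms unchanged. Thus (2.3) cannot hold for both minimizers.

**Step 2: every site of $Z_\alpha$ has neighbours in both $S_\alpha^+$ and $S_\alpha^-$.** On $\Gamma$ this follows from the hypothesis. By (2.3), a free site of $Z_\alpha$ has neighbours in both sets or in neither.

Suppose that $A$ is a component of the set of sites of the second kind. It has three outer neighbours, all in $Z_\alpha$ and all adjacent to both $S^\pm_\alpha$. Contracting $A$, $S^+_\alpha$ and $S^-_\alpha$ yields a $K_{3,3}$ minor, contradicting planarity.

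**Step 3: every sufficiently close configuration $u'$ without antipodal edges has exactly one vortex, of charge one.** Since $u$ takes finitely many values, for each $\alpha$ there is $\beta$ with $S^\pm_\beta(u)\subset S^\pm_\alpha(u')$. By Steps 1 and 2, both sets $S^\pm_\alpha(u')$ are connected and meet $\Gamma$. For the rest of this step, all sets refer to $u'$.

Call $\alpha$ *generic* if $Z_\alpha=\emptyset$. The edges between $S_\alpha^+$ and $S_\alpha^-$ then form a minimal cut. Its planar dual is a simple cycle through the outer face. We regard it as a path $P_\alpha$ that starts and ends outside $\Gamma$, oriented with $S_\alpha^+$ on its left.

For every $\alpha$, each vortex has corners in both $S_\alpha^\pm$. Otherwise its spins would lie in a closed half-circle and its charge would vanish. So $P_\alpha$ visits each vortex exactly once.

Suppose that there are two vortices $p$ and $p'$. Fix any $\alpha$, generic or not. Draw a Jordan curve that crosses $p$ from $S^-_\alpha$ to $S^+_\alpha$, follows a path in $S^+_\alpha$, crosses $p'$, and returns along a path in $S^-_\alpha$.

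For generic $\alpha'$ near $\alpha$, the path $P_{\alpha'}$ starts outside this curve. Up to isotopy within the two plaquettes, it crosses the curve once in $p$, once in $p'$, and nowhere else. In $p$ the curve passes from the right of $P_{\alpha'}$ to its left. Hence $P_{\alpha'}$ visits $p$ first if and only if the curve is clockwise.

The order of $p$ and $p'$ along $P_{\alpha'}$ is therefore constant near every $\alpha$, and so is the same for all generic angles. But $P_{\alpha'+\pi}$ is $P_{\alpha'}$ reversed, a contradiction. Since the total charge is one, the claim follows.

**Step 4: antipodal edges.** Take $u'=e^{i\epsilon\xi}u$, with $\xi$ real and injective and $\epsilon>0$ small. On an antipodal edge of $u$, the new increment is near $+\pi$ in the direction in which $\xi$ decreases.

Suppose that some antipodal edges form a cycle. It has at least four edges. Choosing $\xi$ to increase counterclockwise along all but one of them makes the enclosed charge negative, contrary to Step 3.

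So the antipodal edges form a forest, and any choice of their signs is realized by some $\xi$. For this $\xi$, the configurations $u$ and $u'$ have the same charges. ∎

## 4. Energy estimates

A *box of size $r\ge2$* is a lattice rectangle with side lengths in $[r,2r]$.

**Lemma 4.1.** Let $u$ minimize in a box $P$ of size $r$, with total charge $d$, and put $V=V(\partial P)$.

(a) $E(P)\le CV\log r$. Also $E(P)\le CV\log(2+\ell)+Cr/\ell$ for every $\ell>0$.

(b) Given $\Lambda,\eta>0$, there is $\delta>0$ such that the following holds for all large $r$. If the edges of $\partial P$ split into sets $\gamma,\gamma'$ with $rE(\gamma)\le\Lambda$ and $V(\gamma')\le\delta$, then $E(P)\le(\pi|d|+\eta)\log r$.

*Proof.* For real $\varphi$ on $\partial P$, let $\mathcal D(\varphi)$ be the Dirichlet energy of its discrete harmonic extension. Eliminating the interior sites one at a time gives
$$\mathcal D(\varphi)=\sum_{x,y\in\partial P}H_{xy}(\varphi_x-\varphi_y)^2,\qquad H_{xy}\ge0.$$

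For a proper arc $I$ of $\partial P$, with complementary arc $I'$, we have $\mathcal D(1_I)\le C\log(2+|I|)$. Indeed, the extension
$$\frac{\operatorname{dist}(x,I')}{\operatorname{dist}(x,I)+\operatorname{dist}(x,I')}\Big(1-\frac{\operatorname{dist}(x,I)}{|I|}\Big)_+$$
has gradient $O(1/(1+t))$ at distance $t$ from the endpoints of $I$, and vanishes for $t>2|I|$.

Let $\omega$ be the oscillation of $\varphi$ and $v$ its total variation. The formula for $\mathcal D$ gives $\mathcal D(\varphi)\le\omega\int\mathcal D(1_{\varphi>t})\,dt$, and shows that $\mathcal D(1_S)$ is subadditive over the arcs of $S$. The number of arcs of $\{\varphi>t\}$, integrated over the range of $\varphi$, is $v/2$. Since $\log(2+|I|)\le\log(2+\ell)+|I|/\ell$, we obtain
$$\mathcal D(\varphi)\le C\omega\big(v\log(2+\ell)+\omega r/\ell\big).\tag{4.1}$$
Taking $\ell=r$ gives $\mathcal D(\varphi)\le C\omega v\log r$.

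(a) Let $\varphi$ be the argument of $u$ in $[\alpha,\alpha+2\pi)$. As in [DI], averaging over $\alpha$ gives a choice with $v\le2V$. Also $\omega\le2\pi$. Now use (4.1) and $f(t)\le Ct^2$.

(b) Here constants may depend on $\Lambda$. For $\delta\le1$ we have $|d|\le C$. Choose $|d|$ plaquettes $a_i$ at distance at least $cr$ from each other and from $\partial P$, and put $s=\operatorname{sgn}(d)\sum\sigma_{a_i}$. On $P$ we have $\frac12\|s\|^2\le\pi|d|\log r+C$.

Along $\partial P$ write $m-s=\nabla\varphi_1+\nabla\varphi_2$, where $\nabla\varphi_2$ is $m1_{\gamma'}$ minus its mean. By (4.1), $\mathcal D(\varphi_2)\le C\delta^2\log r$. Also
$$\mathcal D(\varphi_1)\le Cr\sum_{\partial P}|\nabla\varphi_1|^2\le C,$$
as one sees by subtracting the bilinear interpolant of the corner values and then interpolating linearly between opposite sides.

Let $h$ be the harmonic extension of $\varphi_1+\varphi_2$. Applying (2.2) to the competitor $s+\nabla h$ gives
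$$E(P)\le\tfrac12\|s\|^2+\|s\|\|\nabla h\|+C\|\nabla h\|^2+C\le(\pi|d|+C\delta+o(1))\log r.\qquad∎$$

Now let $u$ minimize in a square $Q$ of side $n$, and fix a site $x\in Q$. For integers $2\le r\le n$, the set $P_r=Q\cap Q_r(x)$ is a box of size $r$. Let $\gamma_r$ be the set of edges of $\partial P_r$ not in $\partial Q$. Put $\nu_r(x)=V(\partial Q\cap Q_r(x))$.

**Lemma 4.2.** For integers $2\le r<R\le n$,
$$E(P_r)\le C\nu_R(x)\log R+C\,\frac{\log r\,\log R}{\log(R/r)}.$$

The argument is in the spirit of [S1]. The interior case $R=2r$ recovers the planar bound of [GM].

*Proof.* Write $E_s=E(P_s)$. For $r<s\le R$, Lemma 4.1(a) and Cauchy–Schwarz give
$$E_s\le C\log s\,\big(\nu_R+\sqrt{s(E_s-E_{s-1})}\big).$$
If $E_r>2C\nu_R\log R$, the first term can be absorbed for all these $s$. Then
$$\frac1{E_{s-1}}-\frac1{E_s}\ge\frac{E_s-E_{s-1}}{E_s^2}\ge\frac c{s\log^2s}.$$
Summing gives $1/E_r\ge c(1/\log r-1/\log R)$. ∎

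**Lemma 4.3.** Let $u$ minimize in $Q_r(x)$ with energy at most $\Lambda$, and let $r$ be large.

(a) For each $\delta>0$ there is $\kappa=\kappa(\Lambda,\delta)>0$ such that $V(\partial Q_s(x))\le\delta$ for some $s\in[\kappa r,r]$.

(b) In $Q_{cr}(x)$ we have $|m_e|\le C/r$, and $|m_e-m_{e'}|\le Cr^{-1}(|e-e'|/r)^\beta$ for edges with the same direction. Here $c,C,\beta>0$ depend on $\Lambda$.

*Proof.* Part (a) follows by summing $E(\partial Q_s)\ge cV(\partial Q_s)^2/s$ over $s$.

For (b), choose $\delta$ so that $\frac12\le f''\le2$ on $[-\delta,\delta]$. By (a) and Lemma 2.1, $u=e^{i\theta}$ in $Q_{\kappa r}(x)$ with $\operatorname{osc}\theta\le\delta$. Subtracting (2.3) at neighbouring sites shows that $v=\theta(\cdot+e_i)-\theta$ solves $\sum_{z\sim y}c_{yz}(v_z-v_y)=0$, with symmetric coefficients in $[\frac12,2]$.

For solutions of such equations in $Q_{2s}$, the discrete De Giorgi–Moser estimates [De] state that
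$$\sup_{Q_s}|v|+s^\beta[v]_{C^\beta(Q_s)}\le Cs^{-1}\|v\|_{\ell^2(Q_{2s})}.$$
Since $\|v\|^2\le C\Lambda$, this proves (b). ∎

## 5. Proof of Theorem 1(a)

Let $u$ be a ground state, and let $B_r$ be the set of edges with midpoint in the disc of radius $r$ about the origin. Letting $R\to\infty$ in Lemma 4.2 shows that
$$L:=\liminf_{k\to\infty}\frac{E(B_{4^k})}{\log4^k}<\infty.$$
Hence $E(B_{4r}\setminus B_r)\le(L+o(1))\log4$ along a sequence of radii $r=4^k\to\infty$.

Regard $m$ as a vector field. By Lemma 4.3(b), a subsequence of the fields $r\,m(r\,\cdot)$ converges locally uniformly on the annulus $1<|x|<4$. The limit is continuous and curl-free, with circulation $2\pi d$ for some integer $d$. So it equals $d\,\nabla\arg x+\nabla h$ with $h\in C^1$. Fatou's lemma gives
$$\pi d^2\log4+\tfrac12\int|\nabla h|^2\le L\log4.$$
On the other hand, Lemma 4.1(b) applied to $Q_{2r}(0)$ gives $L\le\pi|d|$. Therefore $|d|\le1$ and $h$ is constant.

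If $d=0$, then $V(\partial Q_{2r})\to0$, and $u$ is constant by Lemma 2.1. Otherwise we may conjugate $u$ so that $d=1$. For large $r$ in the subsequence, $m$ is then positive and small along $\partial Q_{2r}$. By Theorem 5, $Q_{2r}$ contains exactly one vortex. Thus $u$ has exactly one vortex $a$, of charge one.

Write $\sigma=\sigma_a$ and $m=\sigma+\nabla w$. Along $\partial Q_{2r}$ we have $|\nabla w|\le C/r$, so these boundary values of $w$ have an extension $\tilde w$ with $|\nabla\tilde w|\le C/r$. As $\sigma$ is divergence-free, it is orthogonal to $\nabla(w-\tilde w)$ in $Q_{2r}$. Minimality and (2.2) with $s=\sigma$ give
$$c\sum_{Q_{2r}}|\nabla w|^2\le C\sum_{Q_{2r}}|\nabla\tilde w|^2+C\sum|\sigma|^3\le C.\tag{5.1}$$
Hence $\nabla w\in\ell^2$, and (2.4) completes the proof. ∎

**The relative energy.** Let $\mathcal H=\{w:\nabla w\in\ell^2\}$, modulo constants. Finitely supported functions are dense in $\mathcal H$, because $\mathbb Z^2$ is recurrent. As in [HO], define
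$$\mathcal E(w)=\sum\big[f(\sigma+\nabla w)-\sigma\nabla w-\tfrac12\sigma^2\big]=\sum\big[\tfrac12|\nabla w|^2+W(\sigma+\nabla w)\big].$$
The summands are bounded in absolute value by $C|\nabla w|^2+C|\sigma|^3$, so $\mathcal E$ is finite and continuous on $\mathcal H$. Under a finitely supported change of $w$, it changes exactly as the energy does. Consequently **every ground state with a positive vortex at $a$ minimizes $\mathcal E$ on $\mathcal H$**.

## 6. Proof of Theorem 1(c)

If $f$ is strictly convex on $[-\pi,\pi]$, then $\mathcal E$ is strictly convex on the convex set $\{|\sigma+\nabla w|\le\pi\}$, and uniqueness follows. In the screw dislocation model, $\frac12\|\nabla w\|^2=\mathcal E(w)\le\mathcal E(0)\le0$, so the vortex is exactly $m=\sigma_a$.

The XY potential is not convex and needs a separate argument. Put
$$F(t,s)=f(t+s)-f(t)-f'(t)s=(1-\cos s)\cos t-(s-\sin s)\sin t.$$
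If $w_0\in\mathcal H$ and $\mu=\sigma+\nabla w_0$ satisfies (2.3) everywhere, then
$$\mathcal E(w_0+\varphi)-\mathcal E(w_0)=\sum_eF(\mu_e,\nabla_e\varphi)\qquad(\varphi\in\mathcal H).\tag{6.1}$$
This holds for finitely supported $\varphi$ by summation by parts, and in general by continuity. Let $m=\sigma+\nabla w$ be a ground state.

**Step 1: $|m_e|<120^\circ$ on every edge.** Let $m_{xy}=t\in[0,\pi]$. The function $(G(\cdot-x)-G(\cdot-y))/\pi$ has Dirichlet energy $2$. It equals $-\frac12$ at $x$, $\frac12$ at $y$, and $\pm(\frac2\pi-\frac12)$ at the other four corners of the two plaquettes adjacent to $xy$.

Change those four values to $\pm\frac16$, and call the result $\varphi$. The original function is harmonic at these sites, so the energy increases by $20(\frac23-\frac2\pi)^2<0.019$. Now $\varphi$ increases by $1$ along $xy$, and by $\frac13$ along each edge of the two three-edge paths from $x$ to $y$. The remaining edges have
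$$\sum|\nabla\varphi|^2<2.019-1-\tfrac23<0.36.$$

Define $\varrho\ge0$ and $\phi$ by $\varrho e^{i\phi}=(1-\cos\frac s3)+i(\frac s3-\sin\frac s3)$. Then $F(t',s/3)=\varrho\cos(t'+\phi)$. Along each three-edge path, the values of $m$ sum to $t$ modulo $2\pi$.

If $\xi_1+\xi_2+\xi_3\equiv T\pmod{2\pi}$, then
$$\textstyle\sum\cos\xi_i\le3\cos\big(\frac13\operatorname{dist}(T,2\pi\mathbb Z)\big).$$
Indeed, two unequal angles can be replaced by equal ones with the same sum modulo $2\pi$ and a larger sum of cosines. The only exception is when they sum to $\pi$, and then the total is at most $1$. So the maximum occurs at equal angles.

Applying (6.1) to $s\varphi$ now gives
$$0\le F(t,s)+6\varrho\cos\big(\tfrac13\operatorname{dist}(t+3\phi,2\pi\mathbb Z)\big)+0.18s^2.\tag{6.2}$$
Letting $s\to0$ yields $\cos t+\frac23\cos\frac t3+0.36\ge0$. The left side decreases in $t$ and is below $-0.07$ at $150^\circ$. Hence $t<150^\circ$.

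Suppose that $120^\circ\le t\le150^\circ$, and take $s=2\pi/3$. Then $\varrho<0.2405$ and $39^\circ<3\phi<40^\circ$. The last two terms of (6.2) are at most $6\varrho\cos53^\circ<0.87$ and $0.79$. The first term is
$$\tfrac32\cos t-\big(\tfrac{2\pi}3-\tfrac{\sqrt3}2\big)\sin t,$$
which is convex on this interval and below $-1.81$ at both ends. This contradicts (6.2).

**Step 2: a symmetric solution.** Put the origin at $a$, so that sites have half-integer coordinates. Let $\tilde f=f$ on $[-\frac\pi2,\frac\pi2]$, and $\tilde f(\pm(\frac\pi2+s))=1+s+s^2$ for $s\ge0$. This function is $C^1$, strictly convex, and satisfies (2.2) for all real $t$.

Minimize $\sum\tilde f(\nabla\arg x+\nabla z)$ over real $z$ on $Q_n(0)$ that vanish on the boundary. By uniqueness, $z$ is odd under reflection in each axis and each diagonal.

In the sector $|x_2|\le x_1$, the function $\theta=\arg x+z$ is odd in $x_2$ and equals $\pm45^\circ$ on the diagonals. The maximum principle gives $|\theta|\le45^\circ$. It also gives $\theta\ge0$ for $x_2>0$, since at a negative minimum a neighbour across the axis would have a larger value.

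At a free site $x=(x_1,\frac12)$ with $x_1\ge\frac32$, the Euler–Lagrange equation gives
$$\sin2\theta_x\le3\sin(45^\circ-\theta_x).$$
This forces $\theta_x<30^\circ$, because $\sin60^\circ>3\sin15^\circ$.

The argument for (5.1), with competitor $z=0$, bounds $\|\nabla z\|$ uniformly in $n$. A subsequential limit gives a form $m^*=\sigma+\nabla w^*$, with $w^*\in\mathcal H$, that solves (2.3) and has the following properties.

- On the four counterclockwise edges of $a$, called *core* edges, $m^*=90^\circ$.
- On all other edges, $|m^*|\le60^\circ$.
- Each core edge has a *bypass*, formed by the other three edges of the adjacent plaquette. Along it, $m^*$ takes the values $45^\circ-\theta_0$, $2\theta_0$, $45^\circ-\theta_0$, for some $\theta_0\in[0,30^\circ]$.

The four bypasses are edge-disjoint.

**Step 3: comparison.** Put $\tau=m-m^*$. Since $w$ minimizes $\mathcal E$, (6.1) gives
$$\sum_eF(m^*_e,\tau_e)\le0.\tag{6.3}$$
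We have $\partial_sF(t,s)=2\cos(t+s/2)\sin(s/2)$. On a non-core edge, $|m^*|\le60^\circ$ and $|m|<120^\circ$. Thus $F(m^*_e,s)$ increases strictly from zero as $s$ moves from $0$ to $\tau_e$.

On a core edge the term is $\sin\tau-\tau$, which is positive if $\tau<0$. If $\tau>0$, then $\tau<\pi/6$ by Step 1, and the term is at least $-\tau^3/6\ge-0.088\tau^2$.

In this last case, let $t_i$ and $\tau_i$ be the values of $m^*$ and $\tau$ on the bypass. Since $\sum\tau_i=\tau$, we can choose $0\le s_i\le(\tau_i)_+$ with $\sum s_i=\tau$. Taylor's formula on $[0,\pi/6]$ gives
$$F(t_i,\tau_i)\ge F(t_i,s_i)\ge k(t_i)s_i^2,\qquad k(t)=0.48\cos t-0.09\sin t.$$
The function $k$ is positive and concave on $[0,60^\circ]$, so $\sum1/k(t_i)$ is convex in $\theta_0$. It is less than $9.4$ at $\theta_0=0$ and less than $10.8$ at $\theta_0=30^\circ$. By Cauchy–Schwarz, the bypass contributes at least $\tau^2/10.8>0.088\tau^2$.

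So the sum in (6.3) is positive unless $\tau\equiv0$. Hence $m=m^*$. ∎

## 7. Proof of Theorem 2

Distances between plaquettes are measured here in the sup norm. Suppose that the theorem fails. Then there is a sequence of minimizers in squares $Q_{R_0}(a)$ for which the distance $\rho$ from the vortex $a$ to a nearest other vortex $b$ satisfies $\rho/R_0\to0$.

If $b$ has another vortex at distance less than $0.9\rho$, replace $a$ by $b$ and repeat. This process terminates, and moves $a$ by at most ten times the original $\rho$. We may therefore assume that neither $a$ nor $b$ has another vortex at distance less than $0.9\rho$.

Limits centred at $a$ or $b$ are nonconstant ground states. By §5, along a subsequence $\rho\to\infty$ and $q(a),q(b)\in\{\pm1\}$. The existence of such a limit also shows that $\mathcal E_0=\inf\mathcal E$ is finite.

Choose $R\le\rho^2$ with $R/\rho\to\infty$ such that $u$ minimizes in $Q_{3R}(a)$. Lemma 4.2 gives
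$$E(Q_R(a))\le C\log^2\rho.\tag{7.1}$$

**Step 1: a potential.** Let $v$ be a plaquette within distance $2\rho$ of $a$. Outside $Q_{3\rho}(a)$, the form $\sigma_v-\sigma_a$ is a gradient $\nabla\phi_v$ and is $O(\rho/|x-a|^2)$. Normalize $\phi_v$ to vanish at a fixed site of $\partial Q_R(a)$.

Take a cutoff $\chi$ equal to $0$ on $Q_{R/2}(a)$ and to $1$ on and outside $\partial Q_R(a)$, with $|\nabla\chi|\le C/R$. Define
$$\beta_v=\sigma_v-\sigma_a-\nabla(\chi\phi_v),\qquad \Phi(v)=\langle m,\beta_v\rangle.$$
The form $\beta_v$ vanishes on and outside $\partial Q_R(a)$. By (2.4),
$$\|\beta_v-\beta_{v'}\|^2=4\pi G(v-v')+O(\rho^2/R^2).\tag{7.2}$$

As a function of $v$, $\sigma_v(e)$ has Laplacian $2\pi(1_{v=e_R}-1_{v=e_L})$. Where $\chi\ne0$, the value $\phi_v(x)$ is a sum of $\sigma_v-\sigma_a$ over distant edges, so it is harmonic in $v$. Hence $\Delta\Phi=-4\pi^2q$.

It follows that, for $p\in\{a,b\}$, the function
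$$\Psi_p(v)=q(p)\big(\Phi(v)-\Phi(p)\big)+2\pi G(v-p)$$
is exactly harmonic within distance $0.7\rho$ of $p$. It vanishes at $p$.

**Step 2: $\Psi_p\ge-o(1)$ uniformly within distance $0.7\rho$ of $p$.** We move the vortex from $p$ to $v$. By conjugation, assume that $q(p)=1$.

By (7.1), some square $P=Q_r(p)$ with $0.8\rho\le r\le0.85\rho$ has $E(\partial P)\le C\rho^{-1}\log^2\rho$. In $P$ write
$$m=\sigma_p+\nabla h+\nabla z,$$
where $h$ is harmonic in the interior and $z=0$ on $\partial P$. Extend $z$ by zero. Then $\|\nabla h\|^2+\|\nabla z\|^2\le C\log^2\rho$.

We claim that
$$\max_P|\nabla h|\le C\rho^{-1/2}\log^2\rho.\tag{7.3}$$
The boundary values of $h$ have Lipschitz constant at most $C\rho^{-1/2}\log\rho$. By the gambler's ruin estimate, a random walk started next to $\partial P$ travels distance $k$ before hitting $\partial P$ with probability at most $C/k$. Summing over $k\le2\rho$ proves (7.3) on edges that touch $\partial P$. The maximum principle for the differences of $h$ then gives it everywhere.

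Fix $\eta>0$ and a finitely supported $z^*$ with $\mathcal E(z^*)\le\mathcal E_0+\eta$. Let $z_v^*$ be its translate centred at $v$. For large $\rho$ it is supported in the interior of $P$. With $\beta=\beta_v-\beta_p$, the form
$$m'=m+\beta-\nabla z+\nabla z_v^*$$
is a competitor in $Q_R(a)$. In $P$ it equals $\sigma_v+\nabla h+\nabla z_v^*$.

Both $m-\nabla z$ and $\beta$ are divergence-free in the interior of $P$, so they are orthogonal to $\nabla z$ and $\nabla z_v^*$. Summing over $Q_R(a)$, we get
$$\tfrac12\|m'\|^2-\tfrac12\|m\|^2=\langle m,\beta\rangle+\tfrac12\|\beta\|^2+\tfrac12\|\nabla z^*\|^2-\tfrac12\|\nabla z\|^2.$$

Next we compare the sums of $W$, using (2.1).

- Outside $P$ we have $|\beta|\le C/\rho$, so the sums of $W(m')$ and $W(m)$ differ by $O(\rho^{-1}\log^2\rho)$.
- Inside $P$, deleting $\nabla h$ from the argument of $W$ changes either sum by $O(\rho^{-1/2}\log^4\rho)$, by (7.3).
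- The sums of $|W(\sigma_p)|$ and $|W(\sigma_v)|$ outside $P$ are $O(1/\rho)$.

Together with (7.2), these estimates give
$$0\le\sum f(m')-\sum f(m)=\Psi_p(v)+\mathcal E(z^*)-\mathcal E(z)+o(1)\le\Psi_p(v)+\eta+o(1),$$
where $\mathcal E(z)$ is taken relative to $\sigma_p$. Since $\eta$ is arbitrary, Step 2 follows.

**Step 3: conclusion.** The discrete Harnack inequality and $\Psi_p(p)=0$ imply that $\Psi_p\to0$ uniformly within distance $0.6\rho$ of $p$. Consider $q(a)\Psi_a-q(b)\Psi_b$, in which $\Phi(v)$ cancels. We find that
$$q(a)G(v-a)-q(b)G(v-b)$$
has oscillation $o(1)$ within distance $0.1\rho$ of $(a+b)/2$.

Rescale by $\rho$ and pass to a subsequence. Then $\log|x|\pm\log|x-x_0|$, with $x_0\ne0$, is constant on an open set. This is impossible, since the function is real-analytic away from $\{0,x_0\}$ and unbounded near $0$. ∎

## 8. Proofs of Theorem 3, Theorem 1(b) and Proposition 6

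We first adapt the vortex ball construction of Jerrard and Sandier [J, S2].

Spread the energy over the plane as follows. Cut each vortex-free plaquette into two triangles, and let $j$ be the gradient of the piecewise affine interpolation of a local phase. Give the plaquette the density $f(j_1)+f(j_2)$, whose integral is half the energy of its four edges. Give each vortex plaquette half the energy of its edges, which is at least some $c_0>0$.

Let $\gamma$ be a curve that avoids the vortex plaquettes, with unit tangent $T$. By (2.2), for every real $\lambda$,
$$\int_\gamma\big(f(j_1)+f(j_2)\big)\ge\lambda\int_\gamma j\cdot T-|\gamma|\big(\tfrac12\lambda^2+C|\lambda|^3\big).\tag{8.1}$$

**Lemma 8.1.** There is $r_0$ with the following property. Consider $J\ge1$ vortices and $R\ge r_0J$. Suppose that $u$ is defined, and has no other vortex, within distance $3R$ of them. Then they are covered by disjoint discs $B$ of total radius $R$, each containing a vortex, such that
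$$E\big(\textstyle\bigcup B\big)\ge\frac{c_0}2J+\pi D\log\dfrac R{r_0J},\qquad D=\sum_B|\text{charge in }B|.$$

*Proof.* Start with discs of radius $r_0$ about the vortices and dilate them by $e^t$. Whenever two meet, replace them by a disc that contains both and whose radius is the sum of theirs [SS, Ch. 4]. Stop when the total radius is $R$.

For a circle of radius $r$ enclosing charge $k\neq0$, take $\lambda=\operatorname{sgn}(k)/r$ in (8.1). This shows that $r$ times the energy on the circle is at least $\pi|k|-C/r$. At time $t$ there are at most $J$ discs, all of radius at least $r_0e^t$, and their absolute charges sum to at least $D$.

Integrating in $t$, and adding the energy of the vortex plaquettes, gives the lower bound
$$c_0J+\pi D\log\frac R{r_0J}-\frac{CJ}{r_0}.$$
Now choose $r_0$ large. ∎

### Proof of Theorem 3

We use macroscopic lengths. It suffices to show that every sequence of minimizers with $\varepsilon\to0$ has a subsequence satisfying the conclusion.

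Sample a map $e^{i\varphi}\prod_{i=1}^{|d|}\big((x-b_i)/|x-b_i|\big)^{\operatorname{sgn}d}$ that equals $g$ near $\partial\Omega$, where the $b_i$ are well-separated interior plaquette centres and $\varphi$ is uniformly Lipschitz. This competitor shows that the energy in a fixed neighbourhood of $\overline\Omega$ is at most
$$\pi|d|\log(1/\varepsilon)+C.\tag{8.2}$$
So the number $J$ of vortices is $O(\log(1/\varepsilon))$. If $J=0$, then $d=0$ and there is nothing to prove.

Apply Lemma 8.1 with $R=\rho/\varepsilon$, where $\rho$ is small and fixed. Since $D\ge|d|$, comparison with (8.2) gives $\frac{c_0}2J-\pi|d|\log J\le C$. Hence $J$ is bounded. For every small $\rho$ we then have
$$E\big(\textstyle\bigcup B\big)\ge\pi|d|\log(\rho/\varepsilon)-C,\tag{8.3}$$
with $C$ independent of $\rho$.

Pass to a subsequence along which the vortices converge. Let $a_i\in\overline\Omega$ be the distinct limit points, and let $k_i$ be the total charge converging to $a_i$. By (8.2) and (8.3), the energy at distance more than $3\rho$ from all the $a_i$ is at most $\pi|d|\log(1/\rho)+C$ for small $\varepsilon$.

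Fix a small $\rho_0$ and apply (8.1), with the best $\lambda$, to the circles about $a_i$ with radii $r\in[3\rho,\rho_0]$. As $\varepsilon\to0$, this annulus carries energy at least
$$\pi\kappa_ik_i^2\log(1/\rho)-C.$$
Here $\kappa_i=1$ if $a_i\in\Omega$. If $a_i\in\partial\Omega$, a fixed fraction $\eta$ of each circle lies in an exterior cone and contributes only $O(r)$ to the circulation. Applying (8.1) to the remaining arc gives $\kappa_i=(1-\eta)^{-1}>1$.

Letting $\rho\to0$, we obtain
$$\sum\kappa_ik_i^2\le|d|=\Big|\sum k_i\Big|\le\sum k_i^2.$$
So each $k_i$ is $0$ or $\operatorname{sgn}d$, and $k_i=0$ at boundary points.

Suppose that $k_i=0$ for some $i$. Then (8.3) still holds when the vortices converging to $a_i$ are left out of the construction. By (8.2), the energy in a fixed neighbourhood of $a_i$ is bounded.

Lemma 4.3(a) gives a square about $a_i$ whose boundary variation is less than $1$. Its size is bounded below independently of $\varepsilon$, and we may require it to be small. If $a_i\in\Omega$, it contains only free sites. If $a_i\in\partial\Omega$, the prescribed spins in it oscillate by less than $1$, and one of them lies on its boundary. In both cases Lemma 2.1 shows that the square contains no vortex, a contradiction.

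There are thus exactly $|d|$ limit points. All are interior and have $k_i=\operatorname{sgn}d$. By Theorem 2, exactly one vortex converges to each. ∎

### Proof of Theorem 1(b)

Take $d=1$ in Theorem 3, centre the lattice at the vortex, and pass to a limit. ∎

### Proof of Proposition 6

It suffices to treat $k=2$. In higher dimensions, apply that case to each $(x_1,x_2)$-slice, and note that $u$ has zero energy on the remaining edges.

Let $\lambda=c_1\log n/n$. Let $m$ be the increments of a minimizer with the boundary values of $u$, extended by $u$ outside the square. Put $\tau=m-\nabla(\lambda x_1)$.

For small $|s|$ and $|t|\le\pi$ we have $f(t)-f(s)-f'(s)(t-s)\ge c(t-s)^2$. By summation by parts, the sum of $\tau$ over the horizontal edges is $2\pi\sum_pq(p)p_2$. Minimality therefore gives
$$\|\tau\|^2\le C\lambda\Big|\sum_pq(p)p_2\Big|.\tag{8.4}$$

Suppose that there are $J\ge1$ vortices. Comparison with $u$ gives $J\le C\log^2n$. Apply Lemma 8.1 with $R=\sqrt n$. The energy in the discs is at most $C\|\tau\|^2+C\lambda^2n$, and $\lambda^2n\to0$. Thus $\|\tau\|^2\ge c(J+D\log n)$.

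Grouping the charges by discs bounds the right side of (8.4) by
$$C\lambda(nD+\sqrt n\,J)=Cc_1D\log n+o(J).$$
For small $c_1$ this is a contradiction. So $J=0$, and (8.4) gives $\tau=0$. ∎

## 9. Proof of Theorem 4

We use the notation $P_r$, $\gamma_r$ and $\nu_r$ of §4.

**Lemma 9.1.** There are $\delta>0$ and $K\in\mathbb N$ with the following property. If $x\in\partial Q$, $r\ge2$ is an integer and $\nu_{r^K}(x)\le\delta$, then $P_r$ contains no vortex.

*Proof.* If $r^K\ge n$, use Lemma 2.1. Otherwise put $y_s=sE(\gamma_s)$. The sets $\gamma_s$ are disjoint. So for every large $s$ there is an integer $s'\in[s^{1/11},s]$ with
$$y_{s'}\le\tfrac{10}9\,E(P_s)/\log s.\tag{9.1}$$
Take $K$ even and $\delta\le1$. For $s=r^{K/2}$, Lemma 4.2 gives $E(P_s)\le C\log s$. Thus (9.1) yields a radius at which $y\le\Lambda$, where $\Lambda\ge1$ depends only on $f$.

Now suppose that $s$ is large and $y_s\le\Lambda$. Then $m=O(s^{-1/2})$ on $\gamma_s$. Since $x\in\partial Q$, the set $\gamma_s$ has at most $4s$ edges, so $V(\gamma_s)^2\le8.1y_s$. The total charge $d$ in $P_s$ therefore satisfies
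$$2\pi|d|\le\delta+\sqrt{8.1y_s}.$$
For small $\delta$ this gives $y_s\ge4.8|d|$.

Choose $\delta$ also small enough for Lemma 4.1(b) with $\eta=0.01$. By (9.1), the next radius satisfies
$$y_{s'}\le\tfrac{10}9(\pi|d|+0.01)\le\tfrac34y_s+0.02.$$
After a number $k$ of steps that depends only on $\Lambda$, we reach a radius $s$ with $y_s\le0.09$. Then $V(\partial P_s)<\pi$, so $P_s$ contains no vortex.

All the radii used are at least $r^{K/(2\cdot11^{k+1})}$. For large $K$ they exceed $r$ and are large enough for the estimates above. ∎

Put $M=\sqrt{nE(\partial Q)}$, which we may assume positive, and $\ell=n/M$. Then $V(\partial Q)\le CM$, and Lemma 4.1(a) gives
$$E(Q)\le CM\log(2+\ell).\tag{9.2}$$
Each vortex costs at least $c_0$, so this proves the theorem when $\ell$ is below any fixed constant. Otherwise put $r=\lfloor\ell^{1/(2K+2)}\rfloor$, which is large.

**Vortices at distance at least $r$ from $\partial Q$.** By Theorem 2, these are the centres of disjoint squares of radius $cr$ that contain no other vortex. In such a square, each concentric circuit of radius $s$ has variation at least $2\pi$, and hence energy at least $c/s$. So each square carries energy at least $c\log\ell$. By (9.2), there are at most $CM$ of these vortices.

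**The remaining vortices.** Each lies in $Q_r(x)$ for some boundary site $x$. With $R=r^K$, Lemma 9.1 gives $\nu_R(x)>\delta$, and therefore $E(\partial Q\cap Q_R(x))\ge c/R$.

A boundary edge lies in $Q_R(x)$ for at most $CR$ boundary sites $x$. So there are at most $CR^2E(\partial Q)$ such sites, and the number of these vortices is at most
$$Cr^2R^2E(\partial Q)\le C\ell E(\partial Q)=CM.\qquad∎$$
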